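\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Mfin}{M^{\mathrm{fin}}_{\Gamma}}
\newcommand{\ab}{\mathrm{ab}}

\title[The integral Novikov conjectures in dimension two]{Codimension 2 transfer and the integral Novikov conjectures in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The codimension 2 transfer of Kubota, Schick and Luo recovers the signature of a submanifold from that of the ambient manifold. We attach such a transfer to every relator of a presentation and determine the relations between these transfers. We deduce the integral Novikov conjectures for all groups of cohomological dimension at most two: over any ring, the assembly maps in algebraic $K$-theory and in $L$-theory are injective. No prime is inverted, and no finiteness or geometric condition is imposed on the group. The same holds for the relative assembly maps of every group homomorphism of dimension at most two.
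\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question in the topology of manifolds is how much of the homology of a group survives in the $K$- and $L$-theory of its group ring. Let $\Gamma$ be a group and $R$ a unital ring. There are two assembly maps to consider.

(1) $K$-theoretic assembly

This is the map $H_n(B\Gamma;\bK(R))\to K_n(R\Gamma)$, where $\bK$ is non-connective algebraic $K$-theory. For $R=\Z$ and $n=1$ its cokernel is the Whitehead group.

(2) $L$-theoretic assembly

If $R$ has an involution, this is the map $H_n(B\Gamma;\bL^{\langle-\infty\rangle}(R))\to L_n^{\langle-\infty\rangle}(R\Gamma)$ in quadratic $L$-theory. For $R=\Z$ it computes surgery obstructions of closed manifolds, and its rational injectivity is the Novikov conjecture.

The \emph{integral Novikov conjectures} predict that both maps are injective when $\Gamma$ is torsion-free. They are known for groups that satisfy the Farrell--Jones conjecture, and for groups with a finite classifying space and well-behaved large-scale geometry \cite{CP,GTY,RTY}. For arbitrary groups there are rational results. These cover homology of degree at most two \cite{CGM,Mathai,HS,MO}, and the $K$-theory of $\Z\Gamma$ when the homology of $\Gamma$ is of finite type \cite{BHM}. To our knowledge, the integral conjectures have been open already for fundamental groups of finite aspherical $2$-complexes. For example, Hambleton, Kreck and Teichner \cite{HKT} take a case of the $L$-theoretic conjecture as a hypothesis when they classify $4$-manifolds with such fundamental groups.

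A separate line of work also needs no assumption on the group. It goes back to Gromov and Lawson \cite{GL} and to Hanke, Pape and Schick \cite{HPS}. Higson, Schick and Xie \cite{HSX} proved an invariance theorem for signatures in codimension 2. Kubota and Schick \cite{KS} derived it from a transfer map in $C^*$-algebra $K$-theory, and Luo constructed the transfer in $L$-theory:

\begin{Theorem}[Theorem 1.2 in \cite{Luo}]\label{luo}
Let $N$ be a connected submanifold of codimension $2$, with trivial normal bundle, in a closed connected oriented $m$-manifold $M$. Suppose that the inclusion is injective on $\pi_1$ and surjective on $\pi_2$. Then there is a homomorphism $L_m(\Z\pi_1M)\to L^{\langle-1\rangle}_{m-2}(\Z\pi_1N)$ that sends the surgery obstruction of a normal map to $M$ to the surgery obstruction of its restriction over $N$.
\end{Theorem}

A $2$-cell of an aspherical $2$-complex looks like the normal disc of such a submanifold, with $N$ a point. By using the transfers of all $2$-cells together, we prove the following.

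\begin{Theorem}\label{main}
Let $\Gamma$ be any group of cohomological dimension at most $2$, and let $n\in\Z$.

$(1)$ For every unital ring $R$, the map $H_n(B\Gamma;\bK(R))\to K_n(R\Gamma)$ is injective.

$(2)$ For every unital ring $R$ with involution, the map $H_n(B\Gamma;\bL^{\langle-\infty\rangle}(R))\to L_n^{\langle-\infty\rangle}(R\Gamma)$ is injective.
\end{Theorem}

The geometric criteria mentioned above do not cover these groups. By Sapir's theorem \cite{Sapir}, the fundamental group of a finite aspherical $2$-complex can coarsely contain an expander.

Theorem \ref{main} is a special case of a relative statement, in which the groups may have any dimension and may have torsion. Say that a homomorphism $G\to\Gamma$ has \emph{dimension at most $2$} if $H^k(B\Gamma,BG;V)=0$ for all $k\geq3$ and all $\Z\Gamma$-modules $V$. This holds, for instance, if $B\Gamma$ can be built from $BG$ by attaching cells of dimensions one and two.

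\begin{Theorem}\label{relative}
Let $G\to\Gamma$ be a homomorphism of dimension at most $2$. Let $\bE$ be $\bK$ or $\bL^{\langle-\infty\rangle}$, and let $R$ be a unital ring, with involution in the second case. Then the relative assembly map
\[
\alpha\colon H_n(B\Gamma,BG;\bE(R))\longrightarrow E_n(R\Gamma,RG)
\]
is injective for all $n\in\Z$.
\end{Theorem}

We give two geometric consequences. Here $\bL\langle1\rangle$ is the $1$-connective cover of $\bL(\Z)$.

\begin{Corollary}\label{cornormal}
Let $M$ be a compact connected oriented topological manifold of dimension $m\geq5$ whose fundamental group $\Gamma$ has cohomological dimension at most $2$. Let $f\colon M'\to M$ be a homotopy equivalence of manifolds that is a homeomorphism on the boundary. Then the normal invariant of $f$ maps to zero in $H_m(B\Gamma;\bL(\Z))$. If $M$ is aspherical, then $f$ is normally cobordant to the identity relative to the boundary.
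\end{Corollary}

\begin{Corollary}\label{corfour}
Let $\Gamma$ have cohomological dimension at most $2$.

$(1)$ The assembly map $H_4(B\Gamma;\bL\langle1\rangle)\to L_4(\Z\Gamma)$ is injective, for either decoration $s$ or $h$. So this hypothesis can be deleted from the $s$-cobordism classification in \cite[Theorem C]{HKT}.

$(2)$ Homotopy equivalent closed orientable smooth $4$-manifolds with fundamental group $\Gamma$ are stably diffeomorphic.
\end{Corollary}

The transfer that we use is built from an induced representation taken modulo finite matrices. This idea is due to Kubota; see \cite{KS}, and \cite[Section 3]{Luo} for the algebraic form. The dual classes of $2$-cells were used for a related purpose in \cite{KPT}.

The transfers alone detect only the top cells. They miss, for example, the torsion in $H_1(\Gamma;\Z)$. The new point is that the transfers of an \emph{arbitrary} element, whether or not it is assembled, form a cellular cycle. The key step is an additivity theorem for transfers. The obvious proof of additivity, through the group $\Z^2$, is obstructed in $K$-theory by the Hopf map $\eta$ and by Nil terms. We remove both obstructions by lifting to a nilpotent group of class five.

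The method stops at dimension two. We do not prove the integral conjectures for all torsion-free groups, and we prove nothing about surjectivity.

The paper is organized as follows. Section \ref{setting} replaces the homomorphism $G\to\Gamma$ by a presentation. Section \ref{transfer} constructs the transfer and states the additivity theorem (Theorem \ref{additive}). Section \ref{nilpotent} studies a tower of nilpotent groups, and Section \ref{proofadditive} uses it to prove Theorem \ref{additive}. Section \ref{proofmain} proves Theorem \ref{relative} and its consequences. The Appendix contains two general lemmas on infinite matrices.

\section{Algebraic setting}\label{setting}

We treat the two theories together. Write $\bE$ for $\bK$ or $\bL^{\langle-\infty\rangle}$, and $E_n$ for its homotopy groups. In the second case, all rings, ideals, homomorphisms and functors respect involutions, units are unitary, and direct sums are orthogonal. Group rings carry the involution $rg\mapsto\bar rg^{-1}$, and matrices carry the conjugate transpose.

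For a unital homomorphism $A\to B$, let $E_n(B,A)$ be the $n$-th homotopy group of the cofibre of $\bE(A)\to\bE(B)$. For a homomorphism of groups $G\to\Gamma$ we abbreviate
\[
H_n(\Gamma,G)=H_n(B\Gamma,BG;\bE(R)),\qquad E_n(\Gamma,G)=E_n(R\Gamma,RG).
\]
We use the following standard facts; see \cite{CP,DL,LR,RanickiLower}.

(E1) $\bE$ is a functor on additive categories. It is unchanged by idempotent completion and commutes with filtered colimits. The map on $E_n$ induced by a functor depends only on the isomorphism class of the functor, and is additive under direct sums of functors.

(E2) The assembly map $\alpha\colon B\Gamma_+\wedge\bE(R)\to\bE(R\Gamma)$ is natural in $\Gamma$.

(E3) Write $R[\Z]=R[z,z^{-1}]$. The assembly map for $\Z$ is injective, and
\[
E_n(R[\Z])=H_n(S^1;\bE(R))\oplus \mathrm{Nil}^+\oplus\mathrm{Nil}^-.
\]
In $L$-theory the Nil terms vanish (Shaneson, Ranicki). In $K$-theory, the images of $K_n(R[z])$ and $K_n(R[z^{-1}])$ are $K_n(R)\oplus\mathrm{Nil}^+$ and $K_n(R)\oplus\mathrm{Nil}^-$ (Bass--Heller--Swan).

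\begin{Definition}[residue]
Let $\res\colon E_n(R[\Z])\to\widetilde H_n(S^1;\bE(R))=E_{n-1}(R)$ be the projection given by (E3).
\end{Definition}

For $k\in\Z$, let $[k]\colon\Z\to\Z$ be multiplication by $k$. Then
\begin{equation}\label{degree}
\res\circ[k]_*=k\cdot\res.
\end{equation}
On the image of assembly this holds by (E2). On the Nil terms both sides vanish, since $z\mapsto z^k$ carries each of $R[z]$ and $R[z^{-1}]$ into one of these two rings.

\begin{Construction}[Algebraic setting]\label{presentation}
Let $G\to\Gamma$ have dimension at most $2$.

$(1)$ Choose a free group with basis $(a_i)_{i\in I}$, let $F$ be its free product with $G$, and extend $G\to\Gamma$ to a surjection $q\colon F\to\Gamma$. Put $\Lambda=\ker q$. Choose a lift $\tilde g\in F$ of each $g\in\Gamma$, with $\tilde1=1$. Conjugation makes $\Lambda^{\ab}$ a $\Z\Gamma$-module.

$(2)$ Let $C$ be the cellular chain complex of the universal cover of $B\Gamma$, relative to the preimage $B\Lambda$ of $BF$. It is a complex of free $\Z\Gamma$-modules with $H_k(C)=\widetilde H_{k-1}(\Lambda;\Z)$. Thus $H_k(C)=0$ for $k\leq1$, and $H_2(C)=\Lambda^{\ab}$.

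Since $BF$ is obtained from $BG$ by attaching $1$-cells, we have $H^k(C;V)=0$ for all $k\geq3$ and all $V$. The group $\operatorname{Ext}^1_{\Z\Gamma}(\Lambda^{\ab},V)$ embeds in $H^3(C;V)$. So $\Lambda^{\ab}$ is projective and splits off from $C$ up to chain homotopy. If the other summand had a lowest nonzero homology module $V$, in degree $k\geq3$, then $H^k(C;V)$ would be nonzero. Hence $C$ is chain equivalent to $\Lambda^{\ab}$ placed in degree $2$. In particular,
\begin{equation}\label{Htwo}
H_2(\Lambda;\Z)=0.
\end{equation}

$(3)$ Adding a generator $a_i$ with $q(a_i)=1$ adds a summand $\Z\Gamma$ to $\Lambda^{\ab}$. By the Eilenberg swindle we may therefore assume that $\Lambda^{\ab}$ is free. Fix elements $(r_j)_{j\in J}$ of $\Lambda$ that represent a basis. Then the elements
\[
r_{g,j}=\tilde g\,r_j\,\tilde g^{-1}\qquad(g\in\Gamma,\ j\in J)
\]
represent a basis of $\Lambda^{\ab}$ as an abelian group.

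$(4)$ Each $r_j$ defines a map from the pair of groups $\Z\to1$ to the pair $F\to\Gamma$, and hence a map $(D^2,S^1)\to(B\Gamma,BF)$. By $(2)$ and $(3)$, the resulting map $\bigvee_JS^2\to B\Gamma/BF$ is a homology isomorphism, so it is a stable equivalence. Also $BF/BG=\bigvee_IS^1$. Therefore
\[
H_n(\Gamma,F)=\bigoplus_{j\in J}E_{n-2}(R),\qquad H_n(F,G)=\bigoplus_{i\in I}E_{n-1}(R).
\]
To fix signs, we identify $H_n(D^2,S^1)$ with $\widetilde H_{n-1}(S^1)$ by the boundary map. Then $\partial\colon H_{n+1}(\Gamma,F)\to H_n(F,G)$ is given by the integer matrix $(c_{ij})$, where $c_{ij}$ is the exponent sum of $a_i$ in $r_j$.
\end{Construction}

\section{Transfer map}\label{transfer}

In this section we attach a transfer to every finitely supported homomorphism from $\Lambda$ to a group $P$. For $P=\Z$, one should think of a winding number around finitely many $2$-cells of the universal cover.

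\begin{Definition}[infinite matrices]
For a unital ring $A$, let $M_\Gamma(A)$ be the ring of $\Gamma\times\Gamma$ matrices over $A$ in which every row and every column has finite support. Let $\Mfin(A)$ be the ideal of matrices of finite support, and let $e_g$ be the diagonal matrix unit at $g\in\Gamma$.
\end{Definition}

The following form of the suspension isomorphism is proved in the Appendix; compare \cite[Theorem 3.2]{Luo}.

\begin{Lemma}\label{localization}
Let $T$ be a unital ring that contains $\Mfin(A)$ as a two-sided ideal, with quotient $B$. There is an isomorphism $E_n(B,T)\cong E_{n-1}(A)$. It identifies the boundary map with the map $\iota\colon E_{n-1}(A)\to E_{n-1}(T)$ induced by $A=e_gTe_g\subset T$, for any $g$.

The isomorphism is natural for unital homomorphisms $T\to T'$ whose restriction to the ideal is a composite of maps of the following kinds:

$(a)$ a permutation of the index set;

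$(b)$ conjugation by a diagonal matrix of units;

$(c)$ the entrywise application of a unital homomorphism $A\to A'$.

Maps of the kinds $(a)$ and $(b)$ act on $E_{n-1}(A)$ as the identity.
\end{Lemma}

\begin{Definition}[monomial representation]
Let $P$ be a group. A \emph{monomial representation over $P$} is a homomorphism $\rho\colon F\to M_\Gamma(\Z P)^\times$ such that column $g$ of $\rho(f)$ has a single nonzero entry, which lies in $P$ and in row $q(f)g$. For $w\in\Lambda$ the matrix $\rho(w)$ is diagonal. The \emph{character} of $\rho$ is the homomorphism $\theta\colon\Lambda\to P$ given by $\theta(w)=\rho(w)_{1,1}$.
\end{Definition}

Every homomorphism $\theta\colon\Lambda\to P$ is the character of the induced representation
\[
\rho_\theta(f)_{h,g}=\theta(\tilde h^{-1}f\tilde g),\qquad h=q(f)g.
\]
Conversely, let $\rho$ have character $\theta$, and let $D$ be the diagonal matrix with $D_{g,g}=\rho(\tilde g)_{g,1}$. Computing the $(1,1)$ entry of $\rho(\tilde h^{-1}f\tilde g)$ shows that
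\begin{equation}\label{conjugate}
D^{-1}\rho D=\rho_\theta.
\end{equation}

We call $\theta$ \emph{finitely supported} if, for each $w\in\Lambda$, we have $\theta(\tilde g^{-1}w\tilde g)=1$ for all but finitely many $g$. Equivalently, $\rho(w)-1$ has finite support for each $w\in\Lambda$.

\begin{Construction}[Construction of $\tau_\theta$]
Let $\rho$ be a monomial representation with finitely supported character $\theta$. It extends to a ring homomorphism $RF\to M_\Gamma(RP)$. Modulo finite matrices, this descends to $\bar\rho\colon R\Gamma\to M_\Gamma(RP)/\Mfin(RP)$. Put
\[
T_\rho=\{(x,m)\in R\Gamma\times M_\Gamma(RP)\mid \bar\rho(x)=m+\Mfin(RP)\}.
\]
This ring contains $\Mfin(RP)$ as an ideal, with quotient $R\Gamma$. The homomorphism $\hat\rho=(q,\rho)\colon RF\to T_\rho$ lifts $q$. Using Lemma \ref{localization}, we define the \emph{transfer}
\[
\tau_\theta\colon E_n(\Gamma,F)\longrightarrow E_n(R\Gamma,T_\rho)\cong E_{n-1}(RP).
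\]
For $P=\Z$ we put
\[
t_\theta=\res\circ\tau_\theta\colon E_n(\Gamma,F)\longrightarrow E_{n-2}(R).
\]
\end{Construction}

\begin{Lemma}\label{properties}
Let $\theta\colon\Lambda\to P$ be finitely supported.

$(1)$ The map $\tau_\theta$ does not depend on the choice of $\rho$.

$(2)$ For a homomorphism $\phi\colon P\to P'$, we have $\tau_{\phi\theta}=\phi_*\tau_\theta$.

$(3)$ For $h\in\Gamma$, put $\theta^h(w)=\theta(\tilde h^{-1}w\tilde h)$. Then $\tau_{\theta^h}=\tau_\theta$.

$(4)$ Suppose given a map from a pair of groups $F'\to\Gamma'$ to the pair $F\to\Gamma$. Let $T'=R\Gamma'\times_{R\Gamma}T_\rho$, and let $\hat\rho'\colon RF'\to T'$ be the induced homomorphism. If $y\in E_n(\Gamma,F)$ is the image of $y'\in E_n(\Gamma',F')$, then
\[
\iota(\tau_\theta(y))=\hat\rho'_*(\partial y')\in E_{n-1}(T').
\]
If $T'\to R\Gamma'$ is split by a unital ring homomorphism, then $\iota$ is injective.
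\end{Lemma}

\begin{proof}
Parts $(1)$--$(3)$ follow from the naturality in Lemma \ref{localization}. For $(1)$, use \eqref{conjugate}. For $(2)$, apply $\phi$ to the entries of $\rho$. For $(3)$, reindex $\rho_\theta$ by $g\mapsto gh$. This commutes with left multiplication and gives a monomial representation with character $\theta^h$.

For $(4)$, the homomorphism $T'\to T_\rho$ is the identity on the ideal. So $\tau_\theta(y)$ is the image of $y'$ in $E_n(R\Gamma',T')\cong E_{n-1}(RP)$, and the formula expresses the naturality of the boundary map. A splitting makes $E_n(T')\to E_n(R\Gamma')$ surjective, so $\iota$ is injective by exactness.
\end{proof}

The central property of the transfer is the following. Its proof occupies Sections \ref{nilpotent} and \ref{proofadditive}.

\begin{Theorem}\label{additive}
If $\theta_1,\theta_2\colon\Lambda\to\Z$ are finitely supported, then $t_{\theta_1+\theta_2}=t_{\theta_1}+t_{\theta_2}$.
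\end{Theorem}

\section{A tower of nilpotent groups}\label{nilpotent}

Let $\phi_1,\phi_2\colon\Z^2\to\Z$ be the two projections, and define
\[
\Delta=\res\circ(\phi_1+\phi_2)_*-\res\circ(\phi_1)_*-\res\circ(\phi_2)_*\colon E_n(R[\Z^2])\longrightarrow E_{n-1}(R).
\]
In general $\Delta$ is not zero. We show that it vanishes on every element that comes from a suitable nilpotent group.

\subsection{Construction of the tower}

For $d\geq2$, put
\[
P_d=\Z[x]/(x-1)^{d-1}\rtimes\Z,
\]
where the generator of $\Z$ acts by multiplication by $x$. This is a torsion-free nilpotent group of Hirsch length $d$, with abelianization $P_2=\Z^2$. The kernel of $P_{d+1}\to P_d$ is the centre of $P_{d+1}$. It is infinite cyclic and is generated by $(x-1)^{d-1}$, which is a commutator.

We model $BP_d$ by a closed oriented $d$-dimensional nilmanifold $X_d$. The projection $p_d\colon X_{d+1}\to X_d$ is then a principal circle bundle whose fibre is null-homologous.

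A homomorphism $\phi\colon P_d\to\Z$ gives a map $X_d\to S^1$, and hence a stable cohomotopy class $\langle\phi\rangle\in\pi^1_s(X_d)$.

\begin{Lemma}\label{stable}
In $\pi_s^1(X_5)$ we have $\langle\phi_1+\phi_2\rangle=\langle\phi_1\rangle+\langle\phi_2\rangle$.
\end{Lemma}

\begin{proof}
Give $X_d$ a cell structure with one top cell, and let $\kappa_d\colon X_d\to S^d$ collapse the $(d-1)$-skeleton. Suppose that a class in $\pi_s^{d-1}(X_d)$ has zero image in $H^{d-1}(X_d;\Z)$. By Hopf's theorem it vanishes on the $(d-1)$-skeleton. So it equals $\lambda\circ\kappa_d$ for some $\lambda$ in the stable stem $\pi_1^s$.

This applies to $\delta=\langle\phi_1+\phi_2\rangle-\langle\phi_1\rangle-\langle\phi_2\rangle\in\pi_s^1(X_2)$. It also applies to $\kappa_d\circ p_d\in\pi_s^d(X_{d+1})$, whose cohomology class is Poincar\'e dual to the fibre and hence zero. Thus there are $\lambda_1,\dots,\lambda_4\in\pi_1^s$ with
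\[
\delta=\lambda_1\kappa_2,\qquad\kappa_2p_2=\lambda_2\kappa_3,\qquad\kappa_3p_3=\lambda_3\kappa_4,\qquad\kappa_4p_4=\lambda_4\kappa_5.
\]
The pullback of $\delta$ to $X_5$ is therefore $\lambda_1\lambda_2\lambda_3\lambda_4\kappa_5$. This is zero, because $\pi_4^s=0$.
\end{proof}

\subsection{The $K$- and $L$-theory of the tower}

\begin{Theorem}\label{vanishing}
The composite $E_n(RP_6)\to E_n(R[\Z^2])\xrightarrow{\Delta}E_{n-1}(R)$ is zero.
\end{Theorem}

The proof uses three known results. Let $H^P_n(-;\bE_R)$ be the equivariant homology theory of \cite{DL}. It has $H^P_n(\mathrm{pt};\bE_R)=E_n(RP)$ and $H_n^P(EP;\bE_R)=H_n(BP;\bE(R))$. Let $E_{\mathrm{vc}}P$ be the classifying space for the family of virtually cyclic subgroups.

(FJ) For a virtually poly-$\Z$ group $P$, the map $H_n^P(E_{\mathrm{vc}}P;\bE_R)\to E_n(RP)$ is bijective \cite{BFL}.

(B) For a torsion-free group $P$, the map $H_n^P(EP;\bE_R)\to H_n^P(E_{\mathrm{vc}}P;\bE_R)$ is injective in $K$-theory \cite{Bartels}. It is bijective in $L$-theory, by (E3) and the transitivity principle \cite{LR}.

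(LW) Let $P$ be finitely generated, torsion-free and nilpotent. Roots in $P$ are unique, so centralizers are closed under taking roots. It follows that each nontrivial element lies in a unique maximal cyclic subgroup $C$, and that the commensurator of $C$ is its centralizer $Z_C$. So \cite[Theorem 2.3]{LW} gives a homotopy pushout of $P$-spaces
\[
\begin{tikzcd}
\coprod_C P\times_{Z_C}EZ_C \ar[r]\ar[d] & EP\ar[d]\\
\coprod_C P\times_{Z_C}E(Z_C/C)\ar[r] & E_{\mathrm{vc}}P,
\end{tikzcd}
\]
where $C$ runs through the conjugacy classes of maximal cyclic subgroups.

\begin{proof}[Proof of Theorem \ref{vanishing}]
We first show that $\Delta$ kills two kinds of elements.

(a) \emph{The image of $H_n(BP_5;\bE(R))$.} By (E2), the composite $\res\circ\phi_*\circ\alpha$ on this group is induced by the stable map $\langle\phi\rangle$. So Lemma \ref{stable} applies.

(b) \emph{The image of $E_n(RH)$, for a cyclic subgroup $H\subset\Z^2$.} If $H$ is trivial, all three residues vanish. Otherwise identify $H$ with $\Z$, so that $\phi_1$ and $\phi_2$ restrict to $[k_1]$ and $[k_2]$ for some integers $k_1,k_2$. Then $\phi_1+\phi_2$ restricts to $[k_1+k_2]$, and \eqref{degree} applies.

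In $L$-theory the assembly map for $P_5$ is surjective, by (FJ) and (B). So (a) completes the proof in that case.

Now consider $K$-theory, and put $P=P_6$. For each $C$, the map
\[
H_*^{Z_C}(EZ_C;\bK_R)\longrightarrow H_*^{Z_C}(E(Z_C/C);\bK_R)
\]
is injective, because the injection in (B) for $Z_C$ factors through it. So the Mayer--Vietoris sequence of (LW) has zero boundary maps. By (FJ), the group $K_n(RP)$ is then generated by the images of $H_n(BP;\bK(R))$ and of the groups $H_n^{Z_C}(E(Z_C/C);\bK_R)$. The first image is covered by (a). For the others there are two cases.

If $C$ is central, then $Z_C=P$ and $P/C=P_5$. By induction along $P\to P_5$, the composite
\[
H_n^P(EP_5;\bK_R)\longrightarrow K_n(RP)\longrightarrow K_n(RP_5)
\]
factors through the assembly map for $P_5$. So (a) applies again.

If $C$ is not central, then the image of $Z_C$ in $P^{\ab}=\Z^2$ is cyclic. Otherwise this image would have finite index. Since $P$ is finitely generated nilpotent, $Z_C$ would then have finite index in $P$, and being closed under roots it would equal $P$. The elements under consideration come from $K_n(RZ_C)$, so (b) applies.
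\end{proof}

\section{Proof of Theorem \ref{additive}}\label{proofadditive}

It remains to lift a pair of winding numbers to $P_6$ without losing finite support. We write $\gamma_c$ for the terms of the lower central series.

\begin{Lemma}\label{lift}
Let $P$ be a nilpotent group, and let $P\to A$ be a surjection onto an abelian group. Every finitely supported homomorphism $\theta\colon\Lambda\to A$ lifts to a finitely supported homomorphism $\Theta\colon\Lambda\to P$.
\end{Lemma}

\begin{proof}
Choose $c\geq2$ with $\gamma_cP=1$. Let $\Psi$ be the free group on the symbols $r_{g,j}$. The map $\Psi\to\Lambda$ is bijective on $H_1$ by Construction \ref{presentation}(3), and surjective on $H_2$ by \eqref{Htwo}. By Stallings' theorem \cite{Stallings}, it induces an isomorphism $\Psi/\gamma_c\Psi\cong\Lambda/\gamma_c\Lambda$. So a homomorphism $\Lambda\to P$ can be prescribed arbitrarily on the elements $r_{g,j}$.

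Define $\Theta(r_{g,j})$ to be any lift of $\theta(r_{g,j})$, choosing the lift $1$ whenever $\theta(r_{g,j})=0$. Then $\Theta$ lifts $\theta$. For each $j$, we have $\Theta(r_{g,j})=1$ for all but finitely many $g$.

Let $w\in\Lambda$. Modulo $\gamma_c\Lambda$, which is normal in $F$ and killed by $\Theta$, the element $w$ is a word in finitely many of the $r_{g,j}$. For $h\in\Gamma$, the element $\tilde h^{-1}r_{g,j}\tilde h$ is conjugate in $\Lambda$ to $r_{h^{-1}g,j}$. So $\Theta$ kills it for all but finitely many $h$. Hence $\Theta(\tilde h^{-1}w\tilde h)=1$ for all but finitely many $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{additive}]
Let $\pi\colon P_6\to\Z^2$ be the abelianization. By Lemma \ref{lift}, the homomorphism $(\theta_1,\theta_2)\colon\Lambda\to\Z^2$ has a finitely supported lift $\Theta\colon\Lambda\to P_6$. By Lemma \ref{properties}(2),
\[
t_{\theta_1+\theta_2}-t_{\theta_1}-t_{\theta_2}=\Delta\circ\pi_*\circ\tau_\Theta.
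\]
The right-hand side is zero by Theorem \ref{vanishing}.
\end{proof}

\section{Proof of Theorem \ref{relative}}\label{proofmain}

We compare the exact sequences of the triple $G\to F\to\Gamma$:
\begin{equation}\label{ladder}
\begin{tikzcd}[column sep=small]
H_{n+1}(\Gamma,F)\ar[r,"\partial"]\ar[d,"\alpha"] & H_n(F,G)\ar[r]\ar[d,"\alpha"] & H_n(\Gamma,G)\ar[r]\ar[d,"\alpha"] & H_n(\Gamma,F)\ar[d,"\alpha"]\\
E_{n+1}(\Gamma,F)\ar[r,"\partial"] & E_n(F,G)\ar[r] & E_n(\Gamma,G)\ar[r] & E_n(\Gamma,F).
\end{tikzcd}
\end{equation}
We will show that the transfers detect the cells of dimensions two and one, compatibly with $\partial$.

We need one more piece of notation. Let $R\to B$ be a unital homomorphism, let $u$ be a unit of $B$ that commutes with $R$, and let $\xi\in E_{n-1}(R)=\widetilde H_n(S^1;\bE(R))$. The \emph{symbol} $\{u,\xi\}\in E_n(B)$ is the image of $\alpha(\xi)$ under the homomorphism $R[\Z]\to B$ with $z\mapsto u$. In particular $\res\{z,\xi\}=\xi$. Lemma \ref{symbols} in the Appendix states that $\{u,\xi\}$ is additive in $u$, and computes it for diagonal matrices.

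\subsection{The $2$-cells}

For $j\in J$, let $\theta_j\colon\Lambda\to\Z$ be the coefficient of $r_j=r_{1,j}$ with respect to the basis $(r_{g,k})$ of $\Lambda^{\ab}$. It is finitely supported, and $\theta_j^g$ is the coefficient of $r_{g,j}$. Write $t_j=t_{\theta_j}$.

For any finitely supported $\theta\colon\Lambda\to\Z$, put
\[
\deg_j\theta=\sum_{g\in\Gamma}\theta(r_{g,j}).
\]
If $\rho$ has character $\theta$, then $\deg_j\theta$ is the sum of the exponents of $z$ along the diagonal of $\rho(r_j)$.

\begin{Lemma}\label{formula}
Let $y\in E_n(\Gamma,F)$. Then $t_j(y)=0$ for all but finitely many $j$. For every finitely supported $\theta\colon\Lambda\to\Z$, we have
\[
t_\theta(y)=\sum_{j\in J}(\deg_j\theta)\,t_j(y).
\]
\end{Lemma}

\begin{proof}
The group $\Gamma$ is the filtered colimit of the groups $\Gamma'=F/\Lambda'$, where $\Lambda'$ is the normal closure in $F$ of a finite subset of $\Lambda$. By (E1), the element $y$ comes from some $y'\in E_n(\Gamma',F)$.

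Suppose that $\theta$ vanishes on $\Lambda'$. Then $\rho_\theta$ factors through $\Gamma'$. In the notation of Lemma \ref{properties}(4), the homomorphism $\hat\rho'$ therefore factors through a splitting $R\Gamma'\to T'$. Since $\partial y'$ vanishes in $E_{n-1}(R\Gamma')$, that lemma gives $t_\theta(y)=0$.

Choose a finite set $J'\subset J$ such that the image of $\Lambda'$ in $\Lambda^{\ab}$ lies in the submodule generated by the $r_j$ with $j\in J'$. By the previous paragraph, $t_j(y)=0$ for $j\notin J'$. For general $\theta$, the homomorphism
\[
\theta-\sum_{j\in J'}\sum_{g\in\Gamma}\theta(r_{g,j})\,\theta_j^g
\]
is a finite sum of finitely supported homomorphisms, and it vanishes on $\Lambda'$. So its transfer kills $y$. The formula now follows from Theorem \ref{additive} and Lemma \ref{properties}(3).
\end{proof}

We therefore obtain a homomorphism
\[
t=(t_j)_{j\in J}\colon E_n(\Gamma,F)\longrightarrow\bigoplus_{j\in J}E_{n-2}(R)=H_n(\Gamma,F).
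\]

\begin{Lemma}\label{cells}
The composite $t\circ\alpha$ is the identity of $H_n(\Gamma,F)$.
\end{Lemma}

\begin{proof}
Let $y$ be the image under $\alpha$ of an element $\xi$ of the $j$-th summand. By Construction \ref{presentation}(4), $y$ comes from an element $y'\in E_n(1,\Z)$ with $\partial y'=\{z,\xi\}$, under the map of pairs defined by $r_j$.

Apply Lemma \ref{properties}(4) to this map of pairs and to a finitely supported $\theta\colon\Lambda\to\Z$. Here $T'\to R$ is split by the scalars, so $\iota$ is injective. The unit $\hat\rho'(z)$ is a finite product of units $1+(z^{k_g}-1)e_g$, with $\sum_gk_g=\deg_j\theta$. By Lemma \ref{symbols},
\[
\iota(\tau_\theta(y))=\{\hat\rho'(z),\xi\}=\iota\big((\deg_j\theta)\{z,\xi\}\big).
\]
So $t_\theta(y)=(\deg_j\theta)\,\xi$. Finally, $\deg_j\theta_k$ is $1$ for $k=j$ and $0$ otherwise.
\end{proof}

\subsection{The $1$-cells}

\begin{Lemma}\label{edges}
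For each $i\in I$ there is a homomorphism $s_i\colon E_n(F,G)\to E_{n-1}(R)$ with the following properties.

$(1)$ The composite $s_i\circ\alpha$ is the projection of $H_n(F,G)$ to its $i$-th summand.

$(2)$ For every $y\in E_{n+1}(\Gamma,F)$, we have $s_i(\partial y)=\sum_{j\in J}c_{ij}\,t_j(y)$.
\end{Lemma}

\begin{proof}
Let $\ell$ be the left regular representation of $\Gamma$ by permutation matrices, and let $u=1+(z-1)e_1$. Since $F$ is a free product, we can define a monomial representation $\rho$ over $\Z=\langle z\rangle$ by
\[
\rho|_G=\ell q|_G,\qquad\rho(a_i)=u\cdot\ell q(a_i),\qquad\rho(a_k)=\ell q(a_k)\quad(k\neq i).
\]
For every $f\in F$, the difference $\rho(f)-\ell q(f)$ has finite support. So the character $\varepsilon$ of $\rho$ is finitely supported, and $\sigma(x)=(x,\ell(x))$ defines a splitting $\sigma\colon R\Gamma\to T_\rho$.

The sum of the exponents of all nonzero entries of $\rho(f)$ is a homomorphism $F\to\Z$. It takes the value $1$ on $a_i$, and it vanishes on $G$ and on the other $a_k$. Hence
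\begin{equation}\label{degepsilon}
\deg_j\varepsilon=c_{ij}.
\end{equation}

Because of the splitting, $\iota$ identifies $E_n(R[\Z])$ with the kernel of $E_n(T_\rho)\to E_n(R\Gamma)$. The map $\hat\rho_*-\sigma_*q_*$ takes values in this kernel, so we can define
\[
s_i=\res\circ\iota^{-1}\circ(\hat\rho_*-\sigma_*q_*)\colon E_n(RF)\longrightarrow E_{n-1}(R).
\]
This map vanishes on $E_n(RG)$, since $\hat\rho=\sigma q$ on $RG$. As $G$ is a retract of $F$, we have $E_n(F,G)=E_n(RF)/E_n(RG)$. So $s_i$ is defined on $E_n(F,G)$.

$(1)$ An element $\xi$ of the $k$-th summand assembles to the class of $\{a_k,\xi\}$. If $k\neq i$, then $\hat\rho(a_k)=\sigma q(a_k)$, so $s_i$ kills this class. For $k=i$, Lemma \ref{symbols} gives
\[
(\hat\rho_*-\sigma_*q_*)\{a_i,\xi\}=\{u\cdot\sigma q(a_i),\xi\}-\{\sigma q(a_i),\xi\}=\{u,\xi\}=\iota\{z,\xi\}.
\]
So $s_i\{a_i,\xi\}=\xi$.

$(2)$ The class $\partial y$ is represented by the boundary of $y$ in $E_n(RF)$, which is killed by $q_*$. So Lemma \ref{properties}(4) gives $s_i(\partial y)=t_\varepsilon(y)$. Now apply Lemma \ref{formula} and \eqref{degepsilon}.
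\end{proof}

\subsection{Proof of Theorem \ref{relative} and its consequences}

\begin{proof}[Proof of Theorem \ref{relative}]
We chase diagram \eqref{ladder}. Let $v\in H_n(\Gamma,G)$ satisfy $\alpha(v)=0$. By Lemma \ref{cells}, the image of $v$ in $H_n(\Gamma,F)$ is zero. So $v$ is the image of some $v'\in H_n(F,G)$.

The element $\alpha(v')$ vanishes in $E_n(\Gamma,G)$. Hence $\alpha(v')=\partial y$ for some $y\in E_{n+1}(\Gamma,F)$. By Lemma \ref{edges}, the $i$-th component of $v'$ is
\[
s_i(\alpha(v'))=s_i(\partial y)=\sum_{j\in J}c_{ij}\,t_j(y).
\]
By Construction \ref{presentation}(4), this is the $i$-th component of $\partial(t(y))$. Thus $v'=\partial(t(y))$, and exactness gives $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The homomorphism $1\to\Gamma$ has dimension at most $2$. It has a retraction, so the assembly map for $\Gamma$ is the direct sum of the identity of $E_n(R)$ and the relative assembly map. Apply Theorem \ref{relative}.
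\end{proof}

For the corollaries, recall that the assembly map of \cite{DL} agrees with the one used in surgery theory \cite{HP}. The spectrum $\bL(\Z)$ is the same for all decorations. So Theorem \ref{main}(2) also gives injectivity into $L^s_n(\Z\Gamma)$ and $L_n^h(\Z\Gamma)$. Moreover, if $\Gamma$ has cohomological dimension at most $2$, then
\begin{equation}\label{connective}
H_m(B\Gamma;\bL\langle1\rangle)\longrightarrow H_m(B\Gamma;\bL(\Z))\quad\text{is injective for }m\geq2.
\end{equation}
Indeed, the cofibre of $\bL\langle1\rangle\to\bL(\Z)$ has homotopy only in degrees at most $0$, so $B\Gamma$ has no homology with coefficients in it above degree $2$.

\begin{proof}[Proof of Corollary \ref{cornormal}]
Normal cobordism classes of normal maps to $M$, relative to the boundary, correspond to elements of $H_m(M;\bL\langle1\rangle)$. The surgery obstruction is obtained by mapping to $H_m(B\Gamma;\bL(\Z))$ and applying assembly; see \cite[Chapter 18]{RanickiBlue}. A homotopy equivalence has zero surgery obstruction in $L^h_m(\Z\Gamma)$, so the first claim follows from Theorem \ref{main}(2). If $M$ is aspherical, then $M\simeq B\Gamma$, and the second claim follows from \eqref{connective}.
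\end{proof}

\begin{proof}[Proof of Corollary \ref{corfour}]
Part $(1)$ follows from Theorem \ref{main}(2) and \eqref{connective}. In particular, the restriction $\kappa_2\colon H_2(\Gamma;\Z/2)\to L_4(\Z\Gamma)$ of the assembly map is injective. J.~F.~Davis \cite{Davis} proved that, whenever $\kappa_2$ is injective, homotopy equivalent closed orientable smooth $4$-manifolds with fundamental group $\Gamma$ are stably diffeomorphic. This gives $(2)$.
\end{proof}

\section{Appendix}

We prove the two general lemmas that were used above.

\subsection{Localization at finite matrices}

\begin{proof}[Proof of Lemma \ref{localization}]
For a finite set $S\subset\Gamma$, put $e_S=\sum_{g\in S}e_g$. Let $\mathcal U$ be the additive category of finite direct sums of the right $T$-modules $e_ST$ and $(1-e_S)T$. Let $\mathcal A$ be the full subcategory of finite sums of the modules $e_ST$.

Since $\Mfin(A)$ is an ideal, $e_STe_{S'}$ is the set of $S\times S'$ matrices over $A$. So for each $g$, the assignment $A\mapsto e_gT$ is an equivalence from finitely generated free $A$-modules to $\mathcal A$. Different choices of $g$ give isomorphic functors.

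A morphism from or to an object of $\mathcal A$ has all its entries in $\Mfin(A)$. It therefore factors through the summand cut out by $e_S$, for $S$ large. Thus $\mathcal U$ is $\mathcal A$-filtered in the sense of Karoubi. The morphisms that factor through $\mathcal A$ are exactly those with entries in the ideal, so $\mathcal U/\mathcal A$ is equivalent to the category of finitely generated free $B$-modules. Also, $\mathcal U$ has the same idempotent completion as the category of finitely generated free $T$-modules.

For a Karoubi filtration, $\bE(\mathcal A)\to\bE(\mathcal U)\to\bE(\mathcal U/\mathcal A)$ is a natural fibre sequence, in both theories \cite{CP}. This gives the isomorphism and identifies the boundary map.

A homomorphism $T\to T'$ of the stated form permutes the idempotents $e_S$, so it induces a map of filtered categories. On a corner $e_gTe_g=A$, a map of kind $(a)$ is the identity, a map of kind $(b)$ is an inner automorphism, and a map of kind $(c)$ is the given homomorphism. Naturality follows from (E1).
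\end{proof}

\subsection{Symbols}

\begin{Lemma}\label{symbols}
Let $\xi\in E_{n-1}(R)$.

$(1)$ If $u$ and $v$ are units of $B$ that commute with $R$, then $\{uv,\xi\}=\{u,\xi\}+\{v,\xi\}$.

$(2)$ Let $T$ be as in Lemma \ref{localization}, with $A=RP$. Let $R\to T$ be a unital homomorphism through which $R$ acts on the ideal by scalar matrices. Then for $p\in P$ and $g\in\Gamma$,
\[
\{1+(p-1)e_g,\ \xi\}=\iota\{p,\xi\}.
\]
\end{Lemma}

\begin{proof}
$(1)$ Let $U$ be the discrete group of units of $B$ that commute with $R$. An element $u\in U$ has a class $[u]$ in the reduced stable homotopy group $\pi_1^s(BU)$. By (E2), the symbol $\{u,\xi\}$ is the image of $[u]\wedge\xi$ under
\[
\widetilde H_n(BU;\bE(R))\longrightarrow E_n(RU)\longrightarrow E_n(B).
\]
The map $u\mapsto[u]$ is a homomorphism, which proves $(1)$.

$(2)$ The idempotent $e_g$ commutes with $R$ and with $u=1+(p-1)e_g$. So base change along $R[\Z]\to T$, $z\mapsto u$, is the direct sum of tensoring with $e_gT$ and tensoring with $(1-e_g)T$. The first functor sends $\alpha(\xi)$ to $\iota\{p,\xi\}$. The second factors through the augmentation $R[\Z]\to R$, which kills $\alpha(\xi)$ because $\xi$ is a reduced class. Now apply (E1).
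\end{proof}

\end{document}
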